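\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\UU}{\operatorname{U}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fd}{\mathfrak{d}}
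\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}

\title[Moments at the convexity barrier]{Moments at the convexity barrier on $\UU_n\times\UU_{n-1}$ over number fields: the squarefree level aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a totally real number field and let $\pi$ be a fixed automorphic representation, with cuspidal base change, of a definite unitary group over $F$ in $n\geq 3$ variables. Let $\fq\subset O_F$ be a squarefree product of split primes. We prove an asymptotic formula for the weighted average of the central Rankin--Selberg values of $\pi\times\sigma$, where $\sigma$ runs over the forms of principal level $\fq$ on $\UU_{n-1}$. This family has about the size of the fourth root of the conductor. The relative error is
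\[O\big((\log N(\fq))^{A}P^{-\delta}\big)\]
whenever $\fq$ is a product of $r$ ideals of norm at least $P$, where $r$, $A$ and $\delta>0$ depend only on $n$ and $[F:\Q]$.
\end{abstract}
\maketitle

\section{Introduction}

For a fixed cuspidal representation $\pi$ of $\GL_3$ over a number field and finite order characters $\chi$ of prime conductor $\fq$, Berta \cite{Ber} has recently obtained the bound
\[L(\pi\otimes\chi,\tfrac12)\ll N(\fq)^{3/4-\kappa},\qquad \kappa<\tfrac1{36},\]
building on Munshi \cite{Mun} and Holowinsky--Nelson \cite{HoN}. In arbitrary rank, subconvex bounds are due to Nelson \cite{Nel1,Nel2} in the spectral aspect, to Marshall \cite{Mar} in the depth aspect, and to Hu--Nelson \cite{HN1,HN2} for levels that are squares. It is pointed out in \cite{HN1} that odd exponents at varying primes call for new ideas.

The earlier bounds of Li \cite{Li} and Blomer \cite{Blo} came from moments of non-negative central values, and an asymptotic formula for such a moment says much more than a bound for one of its terms. The critical case is a family whose size is the fourth root of the conductor. There the Lindel\"of hypothesis on average gives back the convexity bound, and we speak of the \emph{convexity barrier}. For much larger families, asymptotic formulae in every rank are in \cite{JN,Yan}. At the barrier, Nelson and Venkatesh \cite{NV} fix a form $\pi$ on $\UU_n$ or $\operatorname{SO}_n$, let $\sigma$ run over a family $\cF$ of forms on the smaller group with large archimedean parameter, and show that the normalized central values satisfy
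\[\frac1{|\cF|}\sum_{\sigma\in\cF}\cL(\pi,\sigma)\longrightarrow\frac12 .\]
Their proof rests on Ratner's theorem. For this reason it gives no rate, and it needs the ramification to grow at one fixed place. Effective forms of Ratner's theorem, such as \cite{LMY}, are also statements at a fixed place.

Our subject is the same moment at squarefree level, where the ramified places vary and the depth at each of them is zero. Let $E/F$ be a CM extension with quadratic character $\eta$, let $V$ be a totally positive definite hermitian space of dimension $n\geq3$, let $G=\UU(V)$, and let $H$ be the unitary group of a hyperplane. Fix an automorphic representation $\pi$ of $G$ whose base change $\Pi$ to $\GL_n/E$ is cuspidal, and a sufficiently large finite set $S$ of places of $F$. Throughout, $\fq$ is a squarefree product of primes outside $S$ that split in $E$. Let $\cF(\fq)$ be the family of tempered automorphic representations $\sigma$ of $H$ that have, outside $S$, a non-zero vector fixed by the principal congruence subgroup of level $\fq$. If the base change $\Sigma$ of $\sigma$ has $s(\sigma)$ cuspidal constituents, put
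\[\cL(\sigma)=2^{-1-s(\sigma)}\prod_{i=1}^nL^{S\fq}(\eta^i,i)\cdot\frac{L^{S\fq}(\Pi\times\Sigma,\frac12)}{L^{S\fq}(\pi,\Ad,1)\,L^{S\fq}(\sigma,\Ad,1)}.\]
We count $\sigma$ with the weight $w(\sigma)=w_S(\sigma)\prod_{\fp\mid\fq}w_\fp(\sigma)$ of \eqref{eq:weights}. The factor $w_S\geq0$ is a fixed function of $\sigma_S$. The other factors satisfy $w_\fp(\sigma)\geq1$, with equality when $\sigma_\fp$ has the largest possible conductor $\fp^{n-1}$. Finally let
\[D(\fq)=\prod_{\fp\mid\fq}\#\{\text{complete flags in }(O_F/\fp)^n\}=N(\fq)^{n(n-1)/2+o(1)}.\]
The conductor of $\Pi\times\Sigma$ is typically of size $N(\fq)^{2n(n-1)}$, which is $D(\fq)^{4+o(1)}$.

\begin{theorem}\label{thm:main}
There are an integer $r$ and constants $A,\delta>0$, depending only on $n$ and $[F:\Q]$, with the following property. If $\fq=\fq_1\cdots\fq_r$ and $N(\fq_i)\geq P\geq2$ for all $i$, then
\[\frac1{D(\fq)}\sum_{\sigma\in\cF(\fq)}w(\sigma)\cL(\sigma)=1+O\big((\log N(\fq))^AP^{-\delta}\big).\]
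\end{theorem}

The formula can be twisted by Hecke eigenvalues (Proposition \ref{prop:twisted}), so subconvexity comes as a by-product.

\begin{corollary}\label{cor:sub}
For $\fq$ as in Theorem \ref{thm:main} and $\sigma\in\cF(\fq)$ we have
\[w_S(\sigma)\cL(\sigma)\ll_\varepsilon N(\fq)^{n(n-1)/2+\varepsilon}P^{-\delta}.\]
\end{corollary}

This applies in particular to the twists of a fixed $\sigma_0$ with $w_S(\sigma_0)>0$ by characters of $\UU_1$ that have conductor $\fq$ and are trivial at $S$.

\begin{remark}
The error in Theorem \ref{thm:main} is a negative power of $N(\fq)$ if $\fq$ is a product of $r$ primes whose norms have comparable logarithms, or if all prime factors of $\fq$ have norm at most $N(\fq)^{1/2r}$. It tends to zero as soon as $\fq$ has $r$ prime factors of norm larger than $(\log N(\fq))^{2A/\delta}$, and hence for almost all $\fq$.
\end{remark}

\begin{remark}
We have not been able to treat prime $\fq$, and our $L$-functions are conjugate self-dual, so the theorem of \cite{Ber} is not a special case. The proof gives a large $r$ and a small $\delta$, and we do not compute them.
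\end{remark}

\subsection{Strategy of the proof and plan of the paper}
As in \cite{NV}, the moment is the mass on $[H]$ of a family of vectors $\phi\in\pi$, and we have to show that $|\phi|^2$ equidistributes on $[G]$. Our vectors are nearly invariant under the compact group
\[U_\fm=\prod_{\fp\mid\fm}\{1+be_{1n}:\ b\in\fp^{-1}O_\fp\},\qquad\fm\mid\fq,\]
where $e_{1n}$ is the elementary matrix. At each place this is a single step of a unipotent flow, so measure classification has nothing to act on. The next theorem takes its place. Write $\cE_\fm\Psi(g)=\int_{U_\fm}\Psi(gu)\,\mathrm du$, and call a function on $[G]$ \emph{balanced} if it has mean zero on every orbit of $\operatorname{SU}(V)(\A)$.

\begin{theorem}\label{thm:equi}
There are $r,A,\delta>0$, depending only on $n$ and $[F:\Q]$, such that the following holds. Let $\fm\mid\fq$ be a product of $r$ ideals of norm at least $P$, and let $\fn$ be prime to $S$ and $\fq$. Let $\phi\in\pi$ be a unit vector, unramified outside $S$ and $\fq$ and fixed by $U_\fm$. Then every balanced function $\Psi$ of level $\fn$ with $|\Psi|\leq1$ satisfies
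\[\int_{[G]}|\phi|^2\,|\cE_\fm\Psi|\ll\big(N(\fn)\log N(\fq)\big)^AP^{-\delta}.\]
\end{theorem}

We do not prove that any given orbit $xU_\fm$ equidistributes. We prove that the bad starting points are rarely Hecke neighbours of each other. By amplification, as in \cite{BL,SiV}, such a set carries little of the mass of a Hecke eigenfunction.

To this end, let $\gamma(x,u)\in G(F)$ be the matrix that carries a fundamental domain to the translate containing $xu$. The behaviour of the orbits through the neighbours of $x$ at a prime $\fl$ is governed by the distribution of the $\gamma(x,u)$ modulo $\fl$. If many neighbours are bad for many $\fl$, these matrices are badly distributed modulo many primes. The inverse sieve of Helfgott--Venkatesh \cite{HV} and Walsh \cite{Wal} then puts many of them on a hypersurface. The factorization of $\fm$ lets us intersect this hypersurface with its translates, in the manner of \cite{EMO,LP}, until only an algebraic subgroup is left. As in the avoidance principle of \cite{LMMS}, the subgroup has small height. A second amplification shows that $\phi$ has little mass near such subgroups.

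The paper is organized as follows.
\begin{itemize}
\item Section \ref{sec:notation} sets up the notation, and Section \ref{sec:sieve} contains the inverse sieve.
\item Section \ref{sec:aut} states what we quote about automorphic representations.
\item Section \ref{sec:key} derives Theorem \ref{thm:main} and Corollary \ref{cor:sub} from Theorem \ref{thm:equi}.
\item Section \ref{sec:amp} reduces Theorem \ref{thm:equi} to two propositions. They are proved in Sections \ref{sec:Z} and \ref{sec:beta}.
\item The appendix computes the weights $w_\fp$.
\end{itemize}

\section{Notation and basic set-up}\label{sec:notation}
Let $\A$ be the ad\`ele ring of $F$. The compact quotients $[G]=G(F)\backslash G(\A)$ and $[H]$ carry their invariant probability measures. Fix an orthogonal basis $e_1,\dots,e_n$ of $V$ such that $H$ is the stabilizer of $e_n$, and rescale the form so that $e_n$ has norm $1$. Fix an embedding $E\subset\CC$ and a non-zero $\vartheta\in O_E$ with $\bar\vartheta=-\vartheta$. We put $d=n^2-1$, let $\fg$ be the Lie algebra of $\operatorname{SU}(V)$ over $F$, and let
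\[W=\{w\in\End_F(\fg):\ \operatorname{tr}w=0\}.\]
The $F$-basis $e_i,\vartheta e_i$ of $V$ gives a basis of $\End_F(V)$. We also fix bases of $\fg$ and $W$.

For a finite place $v$ let $K_v\subset G(F_v)$ be the stabilizer of $\Lambda=O_E^n$. We require $S$ to contain the archimedean places, the places dividing $6n$ or of norm less than $16$, and those at which $E$, $\pi$ or $\Lambda$ ramifies or one of our bases fails to be a basis of the natural lattice. We also require $G(\A)=G(F)G(F_S)K^S$, where $K^S=\prod_{v\notin S}K_v$.

For a split prime $\fl\notin S$ we choose a prime $\fL$ of $E$ above it, and similarly $\mathfrak P$ above $\fp$. This identifies $G(F_\fl)\supset H(F_\fl)$ with $\GL_n(F_\fl)\supset\GL_{n-1}(F_\fl)$, and $G(F_\fl)/K_\fl$ with the set of lattices in $E_\fL^n$.

\subsection{Choice of fundamental domain}
Since $G_\infty$ is compact, $G(F)$ is a cocompact lattice in $G(\A_{\rm fin})$. We fix a compact open strict fundamental domain $\Omega=\Omega_S\times K^S$, so that $[G]=G_\infty\times\Omega$. We choose $\Omega_S$ inside the inverse image, under the determinant, of a fundamental domain for $\det(G(F)\cap K^S)$. Let $K_S$ be a fixed compact open subgroup at the finite places of $S$ with $\Omega_SK_S=\Omega_S$. A function on $[G]$ has \emph{level $\fn$} if it is right invariant under $G_\infty K_S$ and the principal congruence subgroup of level $\fn$ in $K^S$.

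\subsection{Asymptotic notation}
Implied constants may depend on $V$, $\pi$, $S$ and the other fixed data. The exponents $A$, $\delta$ and $O(1)$ depend only on $n$ and $[F:\Q]$, and may change from line to line. We put
\[M=M_0\,N(\fn)\log N(\fq),\]
where the constant $M_0$ is large enough to absorb all implied constants.

An algebraic integer has \emph{size at most $R$} if all its conjugates have absolute value at most $R$. A vector has size at most $R$ if its coordinates are algebraic integers of size at most $R$. We shall often use Cramer's rule in the following form: if a linear system in a bounded number of unknowns has coefficients of size at most $R\geq M$, then its solutions are spanned by vectors of size $R^{O(1)}$.

\subsection{Special elements}
For $x\in\Omega$ and $u\in U_\fm$ we write
\[xu=\gamma(x,u)\,(x\cdot u),\qquad\gamma(x,u)\in G(F),\quad x\cdot u\in\Omega.\]
Then $(x,u)\mapsto x\cdot u$ is an action, and
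\begin{equation}\label{eq:cocycle}
\gamma(x,uu')=\gamma(x,u)\,\gamma(x\cdot u,u').
\end{equation}
By the choice of $\Omega_S$ we have $\gamma(x,u)\in\SL_n(E)$. For a fixed integer $c_0\geq1$, the matrix $c_0N(\fm)\gamma(x,u)$ has size $O(N(\fm))$. We write $\PP_\fm$ for the Haar probability measure on $U_\fm$.

\subsection{Hecke operators}
For a split prime $\fl\notin S$ and a right $K_\fl$-invariant function $f$, let
\[T_\fl f(g)=N(\fl)^{-(n-1)/2}\sum_tf(gt),\]
where $t\Lambda_\fL$ runs over the sublattices of $\Lambda_\fL$ of colength one. The adjoint $T_\fl^*$ is the corresponding sum over superlattices. The eigenvalue of $T_\fl$ on $\pi$ is denoted by $\lambda(\fl)$.

\section{Counting residue classes}\label{sec:sieve}
Put $c=1/(10d)$. Let $L\geq M^A$ with $A$ large, and let $\cP$ be a set of $\gg L/\log L$ primes of $E$ with norm in $[L,2L]$. Let $\nu$ be a probability measure on a finite set of matrices $\gamma\in\SL_n(E)$ that are integral at the primes of $\cP$, and such that $c_0N(\fm)\gamma$ has size $O(N(\fq))$. We write $\nu(\gamma\bmod\fL)$ for the mass of the residue class of $\gamma$. By a \emph{cone} we mean the zero set of a non-zero homogeneous polynomial in the matrix entries.

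The next lemma is a version of Walsh's theorem \cite{Wal}, and the proof follows his idea.

\begin{lemma}\label{lem:sieve}
Suppose that every cone of degree at most $L$ has $\nu$-mass at most $L^{-c}$. Choose $\gamma$ according to $\nu$ and $\fL\in\cP$ uniformly. Then $\nu(\gamma\bmod\fL)>L^{1/4-d}$ with probability at most $3L^{-c}$.
\end{lemma}

\begin{proof}
Call a class modulo $\fL$ heavy if its mass exceeds $L^{1/4-d}$. There are at most $L^{d-1/4}$ heavy classes. Let $\gamma_1,\dots,\gamma_s$ be independent samples of $\nu$, where $s=\lceil L^{d-1/4+c}\rceil$. For each $\fL$, the probability that the class of $\gamma$ is heavy and contains no $\gamma_i$ is
\[\sum_{a\text{ heavy}}\nu(a)(1-\nu(a))^s\leq\frac{L^{d-1/4}}s\leq L^{-c}.\]
Fix the samples so that this bound holds on average over $\fL$.

The homogeneous polynomials of degree $k$ form a space of dimension $\binom{k+d}d$. This is at least $2s$ for some $k\ll s^{1/d}\ll L^{1-2c}$. By Siegel's lemma there is a non-zero such polynomial $f$ that vanishes at all the $\gamma_i$ and has coefficients in $O_E$ of size $\exp(O(k\log N(\fq)))$.

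If the class of $\gamma$ modulo $\fL$ contains a sample, then $\fL$ divides the algebraic integer $f(c_0N(\fm)\gamma)$. By hypothesis this integer is zero with probability at most $L^{-c}$. Otherwise it has $O(k\log N(\fq))$ prime factors, and this is at most $L^{-c}|\cP|$.
\end{proof}

\begin{lemma}\label{lem:sieve2}
Suppose that every cone of degree at most $L$ has $\nu$-mass at most $L^{-d-2}$. Choose $\gamma$ according to $\nu$ and $\fL,\fL'\in\cP$ uniformly and independently. Then, with probability $1-O(L^{-c})$, we have $\fL\neq\fL'$ and $\nu(\gamma\bmod\fL\fL')\leq L^{1/2-2d}$.
\end{lemma}

\begin{proof}
The classes modulo $\fL$ of mass less than $L^{-d-1}$ have total mass $O(1/L)$. If we condition $\nu$ on any other class, every cone of degree at most $L$ gets mass at most $1/L$. Now apply Lemma \ref{lem:sieve} to $\nu$ with the prime $\fL$, and to these conditional measures with the prime $\fL'$.
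\end{proof}

\section{Automorphic representations and the period formula}\label{sec:aut}

\subsection{Temperedness}
We quote the following consequence of base change \cite[Corollaire 5.3]{Lab}, \cite{KMSW}, of the description of the discrete spectrum of $\GL_n$ \cite{MW}, and of the Ramanujan theorem \cite[Theorem 1.2]{Car}.

\begin{theorem}\label{thm:ram}
An irreducible automorphic representation of a totally definite unitary group is either tempered at every place, or has two Satake parameters with ratio $N(\fl)$ at every split prime $\fl$ where it is unramified. The first case holds if its base change is cuspidal.
\end{theorem}

In particular $|\lambda(\fl)|\leq n$. The function $L(\Pi\times\tilde\Pi,s)$ has a simple pole at $s=1$ and no zero on $\operatorname{re}(s)=1$ \cite{Sha}. By the resulting prime number theorem, $|\lambda(\fl)|^2$ has mean value $1$ over the split primes.

Fix a split prime $\fl_0\notin S$ with $\fl_0\nmid\fn\fq$ and $N(\fl_0)\leq M^2$. For $L\geq M^2$ let $\cP_L$ be the set of split primes $\fl\nmid\fl_0\fn\fq$ with $L\leq N(\fl)\leq2L$ and $|\lambda(\fl)|\geq\frac12$. By the above,
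\[|\cP_L|\gg L/\log L.\]

We remove the non-tempered spectrum by a device of Lindenstrauss and Venkatesh \cite{LV}. Let $\Theta$ be the spherical Hecke operator at $\fl_0$ whose Satake transform is the multiple of
\[\prod_{i\neq j}\Big(1-\frac{\alpha_i}{N(\fl_0)\alpha_j}\Big)\]
that takes the value $1$ at $\pi$. On the automorphic spectrum, this product is $\asymp1$ and positive in the first case of Theorem \ref{thm:ram}, and zero in the second. Hence $\Theta$ is self-adjoint, and on the functions in $L^2([G])$ fixed by $K_{\fl_0}K_\fl$ we have
\begin{equation}\label{eq:Theta}
\|\Theta\|\ll1,\qquad\|\Theta T_\fl\|\ll1.
\end{equation}
Moreover
\begin{equation}\label{eq:Theta2}
\Theta^2f(g)=\sum_{s\in\mathcal S}c_sf(gs),\qquad|\mathcal S|,\ |c_s|\leq M^{O(1)},
\end{equation}
where $\mathcal S\subset G(F_{\fl_0})/K_{\fl_0}$ consists of the $s$ for which $s$ and $s^{-1}$ have entries in $\fl_0^{-2n}$.

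\begin{lemma}\label{lem:gap}
Let $\Psi$ be balanced of level $\fn'$, where $N(\fn')\leq M^{O(1)}$ and $|\Psi|\leq1$. Let $\fl\notin S$ be a split prime not dividing $\fn'$. Then the mean of $\Psi(gt)$ over the cosets $t$ occurring in $T_\fl$, or in $T_\fl^*$, is at most $M^{O(1)}N(\fl)^{-1/2}$ in absolute value, for every $g$.
\end{lemma}

\begin{proof}
By strong approximation for $\operatorname{SU}(V)$, no constituent of $\Psi$ is one-dimensional at $\fl$. Since $n\geq3$, the classification of the unitary dual \cite{Tad} bounds its Satake parameters by $N(\fl)^{(n-2)/2}$. So the mean has $L^2$-norm $O(N(\fl)^{-1/2})$. It has level $\fn'$, so its supremum is at most $M^{O(1)}$ times its $L^2$-norm.
\end{proof}

\subsection{The Ichino--Ikeda formula}
For $v\notin S$ give $H(F_v)\cap K_v$ volume $1$, and choose the measure on $H(F_S)$ so that the product is the Tamagawa measure. Let $\sigma\in\cF(\fq)$, and let $\phi\in\pi$ and $\varphi\in\sigma$ be smooth and unramified outside $S\fq$. The Ichino--Ikeda formula, proved in \cite{BCZ}, states that
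\begin{equation}\label{eq:II}
\Big|\int_{[H]}\phi\varphi\Big|^2=\cL(\sigma)\int_{H(F_{S\fq})}\langle h\phi,\phi\rangle\langle h\varphi,\varphi\rangle\,\mathrm dh.
\end{equation}
Both groups have Tamagawa number $2$, so our use of probability measures does not change the constant.

For a smooth vector $\xi\in\pi_v$ put
\[I(\xi,\sigma_v)=\sum_\varphi\int_{H(F_v)}\langle h\xi,\xi\rangle\langle h\varphi,\varphi\rangle\,\mathrm dh\geq0,\]
where $\varphi$ runs over an orthonormal basis of $\sigma_v$ adapted to a maximal compact subgroup. We use the same notation with $S$ in place of $v$. Fix a non-zero finite-dimensional space $\mathcal V_S\subset\pi_S$ of smooth vectors that is stable under $G_\infty$, and shrink $K_S$ so that it acts trivially on $\mathcal V_S$. Let $\mathcal V_\fp\subset\pi_\fp$ be the space fixed by the principal congruence subgroup of level $\fp$. With sums over orthonormal bases, our weights are
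\begin{equation}\label{eq:weights}
w_S(\sigma)=\frac1{\dim\mathcal V_S}\sum_{\xi\in\mathcal B(\mathcal V_S)}I(\xi,\sigma_S),\qquad w_\fp(\sigma)=\sum_{\xi\in\mathcal B(\mathcal V_\fp)}I(\xi,\sigma_\fp).
\end{equation}

\section{The key identity: choice of test vector}\label{sec:key}
In this section we assume Theorem \ref{thm:equi}. Let $\mathcal B$ be an orthonormal basis of the subspace $\mathcal V_S\otimes\bigotimes_{\fp\mid\fq}\mathcal V_\fp$ of $\pi$, taken spherical at the other places. For $t\in H(\A^{S\fq})$ put
\[\Phi_t(g)=\frac1{|\mathcal B|}\sum_{\phi\in\mathcal B}\phi(gt)\overline{\phi(g)}.\]
This function is invariant under $G_\infty K_S$ and under $K_\fp$ for $\fp\mid\fq$. It has level $\fn$ for an ideal $\fn$ that depends only on $t$.

For $\sigma$ in an orthogonal decomposition of $L^2([H])$, tempered or not, put
\[m(\sigma)=\frac1{|\mathcal B|}\sum_{\phi\in\mathcal B}\sum_{\varphi\in\mathcal B(\sigma)}\Big|\int_{[H]}\phi\varphi\Big|^2.\]
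Write $\omega_\pi$ and $\omega_\sigma$ for the spherical functions. Parseval's formula gives the key identity
\begin{equation}\label{eq:key}
\sum_\sigma m(\sigma)\overline{\omega_\sigma(t)}=\int_{[H]}\Phi_t.
\end{equation}
We shall see in a moment that $\prod_{\fp\mid\fq}\dim\mathcal V_\fp=D(\fq)$. So \eqref{eq:II} gives
\begin{equation}\label{eq:m}
m(\sigma)=w(\sigma)\cL(\sigma)/D(\fq)\qquad\text{for }\sigma\in\cF(\fq),
\end{equation}
and $m(\sigma)=0$ for all other tempered $\sigma$.

\subsection{The vector at $\fp\mid\fq$}
The representation $\pi_\fp$ is induced from an unramified unitary character of the upper triangular group $B$, and its norm is that of $L^2(K_\fp)$. Let $\mathcal I$ be the Iwahori subgroup, and let $\xi_\fp$ be the $\mathcal I$-fixed unit vector supported on $B\mathcal I$. Its translates by $K_\fp/\mathcal I$ form an orthonormal basis of $\mathcal V_\fp$.

\begin{lemma}\label{lem:vector}
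For $u\in U_\fp$ we have $\|u\xi_\fp-\xi_\fp\|\leq2N(\fp)^{-1/2}$.
\end{lemma}

\begin{proof}
Let $u=1+be_{1n}$. Modulo $B\cap K_\fp$ on the left, an element of $\mathcal I$ is a lower unipotent matrix $y\equiv1\pmod\fp$. Suppose that $1+by_{n1}$ is a unit, which fails for a proportion at most $1/N(\fp)$ of the $y$. Replacing the first row of $yu$ by $(1,0,\dots,0)$ gives an element $k\in\mathcal I$, and $yuk^{-1}$ is upper triangular with units on the diagonal. Hence $\xi_\fp(yu)=\xi_\fp(y)$. So the unit vectors $u\xi_\fp$ and $\xi_\fp$ agree on a subset of $K_\fp$, outside which each has mass at most $1/N(\fp)$.
\end{proof}

\subsection{The twisted moment}
\begin{proposition}\label{prop:twisted}
For $\fq$ as in Theorem \ref{thm:main},
\[\sum_\sigma m(\sigma)\overline{\omega_\sigma(t)}=\omega_\pi(t)+O(M^AP^{-\delta}).\]
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{eq:weak}
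\int_{[G]}\Phi_t\Psi\ll M^AP^{-\delta}
\end{equation}
for every balanced $\Psi$ of level $\fn$ with $|\Psi|\leq1$. Since $\Psi$ is $K_\fp$-invariant for $\fp\mid\fq$, the left side is an average of integrals $\int(t\phi)\bar\phi\Psi$, where $\phi$ is a unit vector with component $\xi_\fp$ at each $\fp\mid\fq$.

Choose a divisor of each $\fq_i$ that has norm at least $P$ and $O(\log P)$ prime factors, and let $\fm$ be the product of these divisors. Write
\[\phi=\sum_{\fd\mid\fm}\phi_\fd,\qquad\phi_\fd=\cE_{\fm/\fd}\prod_{\fp\mid\fd}(1-\cE_\fp)\phi.\]
By Lemma \ref{lem:vector},
\[\sum_{\fd\mid\fm}N(\fd)^{1/4}\|\phi_\fd\|\leq\prod_{\fp\mid\fm}(1+2N(\fp)^{-1/4})\ll_\varepsilon P^\varepsilon.\]
So the terms $\int(t\phi_\fd)\bar\phi_{\fd'}\Psi$ in which $\fd$ or $\fd'$ has norm larger than $P^{1/4}$ contribute $O(P^{-1/16+\varepsilon})$. In the other terms both vectors are fixed by $U_{\fm'}$, where $\fm'=\fm/[\fd,\fd']$ is a product of $r$ ideals of norm at least $P^{1/2}$. We may therefore replace $\Psi$ by $\cE_{\fm'}\Psi$. By the Cauchy--Schwarz inequality and Theorem \ref{thm:equi}, such a term is $\ll\|\phi_\fd\|\|\phi_{\fd'}\|M^AP^{-\delta}$. This proves \eqref{eq:weak}.

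Now write $\Phi_t=\Phi'+\Phi''$, where $\Phi'$ is a function of the determinant and $\Phi''$ is balanced. Both have level $\fn$. Taking $\Psi$ proportional to $\overline{\Phi''}$ in \eqref{eq:weak} and using $\|\Phi''\|_\infty\leq M^{O(1)}\|\Phi''\|_2$, we get $\|\Phi''\|_\infty\ll M^AP^{-\delta}$. The determinant maps both $H(\A)$ and $G(\A)$ onto $\UU_1(\A)$, so
\[\int_{[H]}\Phi'=\int_{[G]}\Phi'=\int_{[G]}\Phi_t=\omega_\pi(t).\]
The proposition now follows from \eqref{eq:key}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:sub}}
Let $L$ be a small fixed power of $P$. We may assume that $L$ exceeds a large multiple of $(\log N(\fq))^2$, since otherwise both statements follow from Proposition \ref{prop:twisted} with $t=1$ on enlarging $A$. Below, $\fl$ and $\fl'$ are split primes not dividing $\fq$, with norm in $[L,2L]$.

Let $f$ be a fixed symmetric Laurent polynomial in $n-1$ variables, and let $f(\sigma_\fl)$ be its value at the Satake parameters. For a dominant $\kappa\in\Z^{n-1}$ put $\rho(\kappa)=\frac12\sum_{i<j}|\kappa_i-\kappa_j|$. Macdonald's formula \cite[Chapter V]{Mac} gives a finite expansion
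\[f(\sigma_\fl)=\sum_\kappa c_\kappa N(\fl)^{\rho(\kappa)}\overline{\omega_\sigma(\varpi_\fl^\kappa)},\qquad c_\kappa\ll1,\quad c_0=\int f+O(1/L),\]
where the integral is over the compact group $\UU(n-1)$. Since $\pi$ is tempered, the same formula gives $\omega_\pi(\varpi_\fl^\kappa)\ll N(\fl)^{-\rho(\kappa)-\frac12\sum|\kappa_i|}$. Hence Proposition \ref{prop:twisted} yields
\begin{equation}\label{eq:one}
\sum_\sigma m(\sigma)f(\sigma_\fl)\ll1+(L\log N(\fq))^AP^{-\delta},
\end{equation}
and, if $\fl\neq\fl'$ and $\int f=\int f'=0$,
\begin{equation}\label{eq:two}
\sum_\sigma m(\sigma)f(\sigma_\fl)f'(\sigma_{\fl'})\ll L^{-1}+(L\log N(\fq))^AP^{-\delta}.
\end{equation}

Let $\mathsf e_j$ be the elementary symmetric polynomials, and take $f=\sum_{j=0}^{n-1}\mathsf e_j(\alpha)\mathsf e_j(\alpha^{-1})$. On unitary representations this equals $\sum_j|\mathsf e_j|^2$. If $\sigma$ is not tempered, then by Theorem \ref{thm:ram} it has a Satake parameter of absolute value at least $L^{1/2}$, so $f(\sigma_\fl)\gg L$. By \eqref{eq:one} the non-tempered $\sigma$ have total mass $O((\log N(\fq))^AP^{-\delta})$. Proposition \ref{prop:twisted} with $t=1$ and \eqref{eq:m} now give Theorem \ref{thm:main}.

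Given $\sigma_0\in\cF(\fq)$, choose for each $\fl$ a polynomial $f_\fl\in\{\mathsf e_1(\alpha),\ \mathsf e_1(\alpha)\mathsf e_1(\alpha^{-1})-1\}$ and a number $z_\fl$ of modulus one with $z_\fl f_\fl(\sigma_{0,\fl})\geq\frac12$. By \eqref{eq:one} and \eqref{eq:two},
\[m(\sigma_0)\Big(\frac L{\log L}\Big)^2\ll\sum_\sigma m(\sigma)\Big|\sum_\fl z_\fl f_\fl(\sigma_\fl)\Big|^2\ll L+(L\log N(\fq))^AP^{-\delta}.\]
Corollary \ref{cor:sub} follows from \eqref{eq:m} and Proposition \ref{prop:weights}.\qed

\section{Amplification}\label{sec:amp}
From now on $\phi\in\pi$ is a unit vector, unramified outside $S\fq$ and fixed by $U_\fm$. Let $\mu$ be the image on $\Omega$ of the measure $|\phi|^2\,\mathrm dg$. It is a $U_\fm$-invariant probability measure. We identify subsets of $\Omega$ with $G_\infty$-invariant subsets of $[G]$.

\begin{lemma}\label{lem:amp}
Let $\psi_1,\dots,\psi_J\in L^2([G])$ be $K_{\fl_0}$-invariant, with $\langle\psi_i,\phi\rangle\geq a\geq0$ and $\|\Theta\psi_i\|\ll1$ for all $i$. Then
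\[a^2\ll J^{-1}+\max_{i\neq j}|\langle\Theta^2\psi_i,\psi_j\rangle|.\]
\end{lemma}

\begin{proof}
Since $\Theta\phi=\phi$, we have $Ja\leq\|\Theta\sum_i\psi_i\|$. Square and expand.
\end{proof}

We measure in two ways how algebraic an orbit is. First, let $\cZ(\fm,R)$ be the set of $x\in\Omega$ for which some non-zero $w\in W$ of size at most $R$ satisfies
\[\PP_\fm\big(\gamma(x,u)w=w\big)\geq1/R.\]
Second, for $0\leq j<d$ let
\[\beta_j(x;\fm,\Delta)=\sup_X\ \PP_\fm\big(\gamma(x,u)\in X\big),\]
where $X$ runs over the closed subvarieties of $\SL_n(\CC)$ of dimension at most $j$ and degree at most $\Delta$. Here the degree is the sum of the degrees of the irreducible components in the space of matrices. It is invariant under left and right translation, and $\deg(X\cap X')\leq\deg X\deg X'$ by B\'ezout's inequality.

\begin{proposition}\label{prop:Z}
There is a constant $A_1$ such that $\mu(\cZ(\fm,R))\leq1/R$ whenever $R\geq M^2$ and $N(\fm)\geq R^{A_1}$.
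\end{proposition}

\begin{proposition}\label{prop:beta}
For $0\leq j<d$ there is an integer $r_j$ with the following property. If $\Delta\geq M^2$ and $\fm$ is a product of $r_j$ ideals of norm at least $\Delta$, then
\[\int_\Omega\beta_j(x;\fm,\Delta)\,\mathrm d\mu(x)\leq1/\Delta.\]
\end{proposition}

The first proposition is needed for the second. We now deduce Theorem \ref{thm:equi} from the second, with $r=r_{d-1}$. Put
\[L=P^{1/(d+3)},\qquad\epsilon=L^{-c/10},\qquad\cX=\{x:\ |\cE_\fm\Psi(x)|\geq\epsilon\}.\]
We may assume that $L\geq M^A$ with $A$ large, as the theorem is trivial otherwise. It suffices to prove that $\mu(\cX)\ll\epsilon$.

\subsection{Exceptional neighbours}
For distinct $\fl,\fl'\in\cP_L$ let $\mathcal N_{\fl,\fl'}(x)$ be the number of pairs $(t,s)$ with $xts\in\cX$, where $t$ runs over the cosets occurring in $T_\fl T_{\fl'}^*$ and $s\in\mathcal S$. This function is right $K_v$-invariant for all $v\notin S$ not dividing $\fn\fq$.

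\begin{lemma}\label{lem:neigh}
Suppose that $\beta_{d-1}(x;\fm,P)\leq L^{-d-2}$. Then all but a proportion $O(\epsilon^9)$ of the pairs $(\fl,\fl')\in\cP_L^2$ satisfy $\fl\neq\fl'$ and $\mathcal N_{\fl,\fl'}(x)\leq L$.
\end{lemma}

\begin{proof}
Let $\nu$ be the law of $\gamma(x,u)$. A cone of degree at most $L$ meets $\SL_n$ in a proper subvariety of degree at most $nL$, so Lemma \ref{lem:sieve2} applies. Call a class modulo $\fL\fL'$ heavy if its mass exceeds $L^{1/2-2d}$. By Markov's inequality, for all but a proportion $O(L^{-c}/\epsilon)=O(\epsilon^9)$ of the pairs, the two primes are distinct and the heavy classes have total mass at most $\epsilon/4$. Fix such a pair, and fix $s\in\mathcal S$.

The group $\mathsf G=\SL_n(O_E/\fL\fL')$ acts on the set $\mathsf Y$ of cosets $t$, which is a product of two projective spaces. The function $\Psi_s(g)=\Psi(gs)$ is balanced, and its level has norm $M^{O(1)}$. We have
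\[\cE_\fm\Psi(xts)=\int_{U_\fm}\Psi_s((x\cdot u)t)\,\mathrm du.\]
At $\fl\fl'$ the component of $x\cdot u$ is $\gamma(x,u)^{-1}x_{\fl\fl'}$. Its other components matter only through one of $M^{O(1)}$ cosets, with representatives $y_i$. Put $F_i(z)=\Psi_s(y_iz)$ for $z\in\mathsf Y$. Then, with $z=x_{\fl\fl'}t$,
\begin{equation}\label{eq:conv}
\cE_\fm\Psi(xts)=\sum_i\sum_{g\in\mathsf G}\nu_i(g)F_i(g^{-1}z),
\end{equation}
where the $\nu_i$ are non-negative measures whose sum is the reduction of $\nu$.

Let $\nu_i'$ be $\nu_i$ with the heavy classes removed. Let $F_i'$ be the projection of $F_i$ to the space $\tau$ of functions on $\mathsf Y$ that have mean zero in each of the two variables. By Lemma \ref{lem:gap}, $|F_i-F_i'|\leq M^{O(1)}L^{-1/2}\leq\epsilon/4$. So replacing $\nu_i$ by $\nu_i'$ and then $F_i$ by $F_i'$ changes \eqref{eq:conv} by at most $\epsilon/2$.

The group $\SL_n$ is doubly transitive on projective space. Hence $\tau$ is an irreducible representation of $\mathsf G$, of dimension at least $|\mathsf Y|/4$. By Plancherel's formula on $\mathsf G$,
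\[\sum_{z\in\mathsf Y}\Big|\sum_g\nu_i'(g)F_i'(g^{-1}z)\Big|^2\leq\|\tau(\nu_i')\|^2\,|\mathsf Y|\leq\frac{|\mathsf Y||\mathsf G|}{\dim\tau}\sum_g\nu_i'(g)^2\ll L^{1/2}.\]
So \eqref{eq:conv} has absolute value at least $\epsilon$ for at most $M^{O(1)}\epsilon^{-2}L^{1/2}$ values of $t$. After summing over $s$ this is still at most $L$.
\end{proof}

\subsection{Conclusion}
By Proposition \ref{prop:beta} with $\Delta=P$, the hypothesis of Lemma \ref{lem:neigh} holds outside a set of $\mu$-measure $1/L$. Choose $J=\lceil\epsilon^{-2}\rceil$ primes $\fl_1,\dots,\fl_J\in\cP_L$ independently at random. For each $x$ satisfying that hypothesis, the conclusion of the lemma holds for all pairs $(\fl_i,\fl_j)$ with $i\neq j$, with probability $1-O(J^2\epsilon^9)$. We can therefore fix distinct primes $\fl_i$ such that
\[\cX'=\{x\in\cX:\ \mathcal N_{\fl_i,\fl_j}(x)\leq L\text{ for all }i\neq j\}\]
satisfies $\mu(\cX\smallsetminus\cX')\ll\epsilon^5$.

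Put $f=1_{\cX'}\phi$ and $\psi_i=\lambda(\fl_i)^{-1}T_{\fl_i}f$. Then $\langle\psi_i,\phi\rangle=\mu(\cX')$, and $\|\Theta\psi_i\|\ll1$ by \eqref{eq:Theta}. For $i\neq j$, formula \eqref{eq:Theta2} gives
\[|\langle\Theta^2\psi_i,\psi_j\rangle|\leq M^{O(1)}L^{1-n}\int_{[G]}\sum_{t,s}|f(gts)f(g)|\,\mathrm dg\leq M^{O(1)}L^{2-n}.\]
The last step is Schur's test: on $\cX'$, the row sums of this operator are at most $\mathcal N_{\fl_i,\fl_j}\leq L$ and its column sums are at most $\mathcal N_{\fl_j,\fl_i}\leq L$. Since $n\geq3$, the right side is at most $\epsilon^2$. Lemma \ref{lem:amp} gives $\mu(\cX')\ll\epsilon$, and Theorem \ref{thm:equi} follows.\qed

\section{Bounds for $\cZ(\fm,R)$}\label{sec:Z}
Here we prove Proposition \ref{prop:Z}. For $x\in\Omega$ and $\fp\mid\fm$ put
\[e_\fp(x)=x_\fp e_{1n}x_\fp^{-1}\in\mathfrak{sl}_n(O_\fp)\subset\fg\otimes F_\fp.\]
It acts on $V\otimes_FF_\fp$, commutes with $E$, and is skew-adjoint for the trace of the hermitian form. We say that $a\in\End_F(V)$ is \emph{$R$-attached} to $x$ if it has size at most $R$ and commutes with $e_\fp(x)$ modulo $\fp$ for all $\fp\mid\fm$, except for a set of primes whose product has norm at most $R$. Let $\cA_x(R)$ be the $F$-span of these elements. It contains $E$ when $R\geq M$, and it depends only on the components $x_\fp$ with $\fp\mid\fm$.

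\subsection{From fixed vectors to endomorphisms}
\begin{lemma}\label{lem:attach}
If $A_1$ is large and $x\in\cZ(\fm,R)$, then $\cA_x(R^{O(1)})\neq E$.
\end{lemma}

\begin{proof}
Let $w$ be as in the definition of $\cZ(\fm,R)$. If $\gamma(x,u)w=w$, then $u^{-1}x^{-1}w=(x\cdot u)^{-1}w$ is integral at every $\fp\mid\fm$. Write $u_\fp=1+b\varpi_\fp^{-1}e_{1n}$ with $b\in O_\fp$. Then $u_\fp^{-1}x_\fp^{-1}w$ is a polynomial of degree at most $4$ in $b$. If $e_\fp(x)w\not\equiv0\pmod\fp$, its linear coefficient is not integral, so its value is integral for at most $4$ classes of $b$ modulo $\fp$. The components $u_\fp$ are independent and $N(\fp)\geq16$. Hence the product $\fd$ of these primes satisfies $N(\fd)^{-1/2}\geq1/R$, and
\begin{equation}\label{eq:cong}
e_\fp(x)w\equiv0\pmod\fp\qquad\text{for all }\fp\mid\fm/\fd.
\end{equation}

By elimination theory there are fixed polynomials with integer coefficients whose common zeros in $\End(\mathfrak{sl}_n)$, over any algebraically closed field, are the elements killed by some matrix of rank one and trace zero. After clearing a fixed denominator, their values at $w$ are integers of $E$ of size $R^{O(1)}$. By \eqref{eq:cong} they are divisible by every $\mathfrak P$ with $\fp\mid\fm/\fd$, so they vanish. Thus the subalgebra $\fh=\{Y\in\fg:Yw=0\}$ has a complexification $\fh_\CC\subset\mathfrak{sl}_n(\CC)$ that contains a nilpotent matrix of rank one. Also $\fh\neq\fg$, by Schur's lemma.

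The algebra $\fh$ consists of skew-hermitian matrices, so $\CC^n$ is a semisimple $\fh_\CC$-module. An irreducible subalgebra of $\mathfrak{sl}_n(\CC)$ containing a nilpotent matrix of rank one is $\mathfrak{sl}_n$ or a conjugate of $\mathfrak{sp}_n$ \cite[Theorems 1.4 and 1.5]{Kat}. So $\CC^n$ is decomposable or self-dual. In both cases the commutant of $\fh_\CC$ on $V\otimes_F\CC=\CC^n\oplus(\CC^n)^*$ has dimension greater than $2$. By Cramer's rule, some $a\in\End_F(V)\smallsetminus E$ of size $R^{O(1)}$ commutes with $\fh$.

The map $Y\mapsto[Y,a]$ vanishes on the kernel of $Y\mapsto Yw$. So $m[Y,a]=\ell(Yw)$ for a linear map $\ell$ and a non-zero $m\in O_F$, both of size $R^{O(1)}$. By \eqref{eq:cong}, $a$ commutes with $e_\fp(x)$ modulo $\fp$ unless $\fp\mid m\fd$.
\end{proof}

\subsection{A stable algebra}
Let $R_0=R^{O(1)}\geq R$ be the parameter given by Lemma \ref{lem:attach}, and put $R_{i+1}=R_i^C$ for a large constant $C$. The spaces $\cA_x(R_i)$ increase with $i$. So every $x\in\cZ(\fm,R)$ lies in a set
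\[Y=\{x\in\Omega:\ \cA_x(R_i)=\cA_x(R_{i+1})=\cA\},\]
for some $i\leq4n^2$ and some subspace $\cA\supsetneq E$. For given $i$ there are at most $R_i^{C_1}$ possible $\cA$, where $C_1$ does not depend on $C$. Put $L=R_i^{3(C_1+2)}$. Proposition \ref{prop:Z} will follow once we show that
\begin{equation}\label{eq:Y}
\mu(Y)\leq L^{-1/3}.
\end{equation}
We take $C$ large in terms of $C_1$, and then $A_1$ large in terms of $C$. We may assume that $Y$ is not empty.

Products and adjoints of $R_i$-attached elements are $R_{i+1}$-attached, up to a fixed denominator. So $\cA$ is an algebra with a positive involution. It contains $E$, and therefore splits as $\cA^+\oplus\cA^-$ into its $E$-linear and antilinear parts. The algebra $\cA^+$ is semisimple. Let $\cC$ be its centre.

\begin{lemma}\label{lem:centre}
If $\cA^+\neq E$, then $\cC\neq E$.
\end{lemma}

\begin{proof}
Otherwise $\cA^+$ is simple and not commutative, so it is spanned by the elements $a[a',a'']$. Take $x\in Y$. Applying $a\mapsto\vartheta^2a+\vartheta a\vartheta$ to attached elements, we find an $F$-basis $(a_k)$ of $\cA^+$ consisting of $R_i^2$-attached elements. By Cramer's rule, some non-zero $m\in O_F$ of size $R_i^{O(1)}$ is an $O_F$-linear combination of the $a_k[a_{k'},a_{k''}]$. As $N(\fm)$ is large, there is a prime $\fp\mid\fm$ not dividing $m$, modulo which all the $a_k$ commute with $e_\fp(x)$. They then preserve the image of $e_\fp(x)$ in $\Lambda/\mathfrak P\Lambda$, which is a line. Commutators kill this line and $m$ does not, a contradiction.
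\end{proof}

Say that $y\in G(\A_{\rm fin})$ is \emph{near} $Y$ if $y=xts$, where $x\in Y$, $s\in\mathcal S$, and $t$ is a product of at most two elements occurring in operators $T_\fl$ or $T_\fl^*$ with $\fl\in\cP_L$.

\begin{lemma}\label{lem:rigid}
If $\gamma\in G(F)$ and both $y$ and $\gamma y$ are near $Y$, then $\gamma\cA\gamma^{-1}=\cA$.
\end{lemma}

\begin{proof}
Let $x,x'\in Y$ correspond to $y$ and $\gamma y$. Then $\gamma x_\fp=x'_\fp$ for $\fp\mid\fm$, so $e_\fp(x')=\gamma e_\fp(x)\gamma^{-1}$. The matrices $\gamma^{\pm1}$ have denominator $L^{O(1)}$ and are bounded at infinity. So if $a$ is $R_i$-attached to $x$, a non-zero integer multiple of $\gamma a\gamma^{-1}$ is $R_{i+1}$-attached to $x'$.
\end{proof}

\subsection{Conclusion}
Put $f=1_Y\phi$. For $\gg L/\log L$ primes $\fl\in\cP_L$ we construct functions $\psi_\fl$ such that
\begin{equation}\label{eq:psi}
\langle\psi_\fl,\phi\rangle\geq\tfrac12\mu(Y),\qquad\|\Theta\psi_\fl\|\ll1,\qquad\langle\Theta^2\psi_\fl,\psi_{\fl'}\rangle=0\quad(\fl\neq\fl').
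\end{equation}
Lemma \ref{lem:amp} then gives \eqref{eq:Y}.

\emph{Case 1: $\cA^+=E$.} Take a non-zero $a\in\cA^-$. Then $a^*a$ is a non-zero scalar, so $a$ is invertible and $\cA^-=Ea$. If $\gamma\in G(F)$ normalizes $\cA$, then $\gamma=z\,a\gamma a^{-1}$ with $z\in E^\times$. Taking determinants gives $(\det\gamma)^2=z^n$. Since $n\geq3$, the valuation of $\det\gamma$ at a prime of $E$ is never $\pm1$.

Put $\psi_\fl=\lambda(\fl)^{-1}T_\fl f$. The first two conditions in \eqref{eq:psi} are clear. If the supports of $\Theta^2\psi_\fl$ and $\psi_{\fl'}$ met, we would get an element $\gamma$ as in Lemma \ref{lem:rigid} whose determinant has valuation $\pm1$ at $\fL$. This proves the third.

\emph{Case 2: $\cA^+\neq E$.} Here $Y$ can have too many Hecke neighbours in itself for the previous choice to work, and we use the eigenvalue equation to move off $Y$. By Lemma \ref{lem:centre}, $\cC\neq E$. Call a lattice in $E_\fL^n$ \emph{stable} if it is preserved by the maximal order of $\cC$. An element of $G(F)$ that normalizes $\cA$ permutes the stable lattices.

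The algebra $\cC$ has a basis of size $R_i^{O(1)}$. So $\cC\cap\End(\Lambda)$ has index $R_i^{O(1)}$ in the maximal order. After discarding $O(\log R_i)$ primes from $\cP_L$, we may thus assume that $\Lambda_\fL$ is stable and that some element of the maximal order is not scalar modulo $\fL$. Then only $O(L^{n-2})$ sublattices of $\Lambda_\fL$ of colength one are stable. The number of unstable ones is $\kappa N(\fl)^{n-1}$, with $\frac12\leq\kappa\leq2$. We also note:
\begin{equation}\label{eq:unique}
\parbox{0.8\textwidth}{if $\Lambda'\subset\Lambda_\fL$ is unstable of colength one, then $\Lambda_\fL$ is the only stable lattice that contains $\Lambda'$ with colength one.}
\end{equation}
Indeed, $\Lambda'$ would otherwise be the intersection of two stable lattices.

Let $\tilde f$ be the function on $G(\A)$ that equals $\phi$ on $G_\infty\times Y$ and vanishes elsewhere. Let $\tilde g$ be the restriction of $T_\fl^*\tilde f$ to the points $y$ for which $y_\fl\Lambda_\fL$ is unstable. Then $\|\tilde g\|^2=\kappa\|\tilde f\|^2$, and $T_\fl\tilde g=\kappa\tilde f$ at the points with $y_\fl\Lambda_\fL=\Lambda_\fL$. Hence, by \eqref{eq:unique}, the function
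\[\tilde\psi_\fl=\kappa\tilde f-(T_\fl-\lambda(\fl))\tilde g\]
is supported on points near $Y$ whose lattice at $\fl$ is unstable. Let $g$ and $\psi_\fl=\kappa f-(T_\fl-\lambda(\fl))g$ be the functions on $[G]$ obtained by summing over $G(F)$.

Since $\phi$ is an eigenfunction, $\langle\psi_\fl,\phi\rangle=\kappa\mu(Y)$.

Next, the support of $\tilde g$ injects into $[G]$. Suppose that $y$ and $\gamma y$ both lie in it. By Lemma \ref{lem:rigid} and \eqref{eq:unique}, $\gamma$ fixes $\Lambda_\fL$. At the other places, $y$ and $\gamma y$ have the components of points of $\Omega$. So $\gamma\Omega$ meets $\Omega$, and $\gamma=1$. It follows that $\|g\|^2=\kappa\mu(Y)\leq2$, and \eqref{eq:Theta} gives $\|\Theta\psi_\fl\|\ll1$.

Finally, if the supports of $\Theta^2\psi_\fl$ and $\psi_{\fl'}$ met, an element $\gamma$ as in Lemma \ref{lem:rigid} would map an unstable lattice to $\Lambda_\fL$. This is impossible. We have proved \eqref{eq:psi}, and with it Proposition \ref{prop:Z}.\qed

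\section{Bounds for $\beta_j(x;\fm,\Delta)$}\label{sec:beta}
We prove Proposition \ref{prop:beta} by induction on $j$. The hypotheses on $\phi$ pass to divisors of $\fm$, so the induction hypothesis may be used for them.

Given $x$, the matrix $\gamma(x,u)$ determines $u$ modulo $U_\fm\cap K^S$, which has index $N(\fm)$. So $\beta_0(x;\fm,\Delta)\leq\Delta/N(\fm)$, and we can take $r_0=2$.

Let $j\geq1$. Order the $r_j$ factors of $\fm$ by norm, and let $\fm_1$ be the product of the first $14r_{j-1}$. Put
\[\theta=\Delta^{-3},\qquad R=N(\fm_1)^C,\]
where $C$ is a large constant. Each remaining factor has norm at least $N(\fm_1)^{1/(14r_{j-1})}$. Hence, if $r_j$ is large in terms of $C$ and $r_{j-1}$, then $N(\fm)\geq R^{A_1}$ and $\fm$ is a product of $r_{j-1}$ ideals of norm at least $R^2$.

\subsection{Ordinary points}
Call $y\in\Omega$ \emph{ordinary} if
\begin{enumerate}
\item[(a)] $\beta_{j-1}(y;\fm_1,\Delta^2)\leq\theta^2/8$,
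\item[(b)] $\beta_{j-1}(y;\fm,\Delta^2)<1/R$,
\item[(c)] $y\notin\cZ(\fm,R)$.
\end{enumerate}
Apply the induction hypothesis to $(\fm_1,\Delta^{14})$ and to $(\fm,R^2)$, and use Proposition \ref{prop:Z}. This shows that the points that are not ordinary have measure at most $8\Delta^{-8}+2/R\leq10\Delta^{-8}$. Since $\mu$ is $U_\fm$-invariant,
\begin{equation}\label{eq:ord}
\PP_\fm(x\cdot u\text{ is not ordinary})\leq\theta/4
\end{equation}
for all $x$ outside a set of measure $40\Delta^{-5}$. It remains to show that \eqref{eq:ord} implies $\beta_j(x;\fm,\Delta)\leq\Delta^{-2}$.

Suppose not. Passing to a component, we get an irreducible $X$ of dimension at most $j$ and degree at most $\Delta$ such that $\PP_\fm(\gamma(x,u)\in X)\geq\theta$.

\subsection{From a variety to a group}
Put $X_u=\gamma(x,u)^{-1}X$. Let $\mathcal U$ be the set of $u\in U_\fm$ such that $\gamma(x,u)\in X$, the point $y=x\cdot u$ is ordinary, and
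\begin{equation}\label{eq:rich}
\PP_{\fm_1}\big(\gamma(y,u')\in X_u\big)\geq\theta/2.
\end{equation}
By \eqref{eq:cocycle}, the left side of \eqref{eq:rich} is the proportion of the coset $uU_{\fm_1}$ on which $\gamma(x,\cdot)\in X$. Together with \eqref{eq:ord} this gives $\PP_\fm(\mathcal U)\geq\theta-\theta/2-\theta/4=\theta/4$. In particular $\dim X=j$, by (a) and \eqref{eq:rich}.

Let $y$ be ordinary, and consider the irreducible varieties of dimension $j$ and degree at most $\Delta$ that contain $\gamma(y,u')$ with probability at least $\theta/2$ as $u'$ runs over $U_{\fm_1}$. There are at most $4/\theta$ of them. To see this, take $k$ distinct ones and let $s\geq k\theta/2$ be the sum of their probabilities. By (a), any two intersect with probability at most $\theta^2/8$. The Cauchy--Schwarz inequality gives $s^2\leq s+k^2\theta^2/8\leq s+s^2/2$, so $s\leq2$.

The map $u'\mapsto\gamma(y,u')$ on $U_{\fm_1}$ depends only on $y$ modulo $K_S$ and the principal congruence subgroup of level $\fm_1^2$. So there are only $N(\fm_1)^{O(1)}$ such maps, and $X_u$ takes only $N(\fm_1)^{O(1)}$ values on $\mathcal U$. If $C$ is large, some value $X'$ is therefore taken with probability at least $1/R$.

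Choose $u_0\in\mathcal U$ with $X_{u_0}=X'$ and put $y=x\cdot u_0$. Then $1\in X'$. Let
\[\Gamma=\{g\in\SL_n(\CC):\ gX'=X'\}\subset X'.\]
By \eqref{eq:cocycle} we have $X_{u_0u}=\gamma(y,u)^{-1}X'$, so
\begin{equation}\label{eq:stab}
\PP_\fm\big(\gamma(y,u)\in\Gamma\big)\geq1/R.
\end{equation}
If $\Gamma\neq X'$, there are $g,g'\in X'$ with $gg'\notin X'$. Then $X'\cap X'g'^{-1}$ contains $\Gamma$, has dimension less than $j$ and has degree at most $\Delta^2$. This contradicts (b) and \eqref{eq:stab}. So $X'=\Gamma$ is a connected algebraic group of dimension $j$.

\subsection{Conclusion}
Let $\Gamma_0$ be the set of those $\gamma(y,u')$, $u'\in U_{\fm_1}$, that lie in $\Gamma$. These are unitary matrices, and they preserve the Lie algebra of $\Gamma$, a non-zero proper subspace of $\mathfrak{sl}_n(\CC)$. So they commute with the orthogonal projection onto it, and hence fix a non-zero vector of $W\otimes_F\CC$.

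The equations for a $\Gamma_0$-fixed vector are linear over $F$, and after clearing denominators their coefficients have size $N(\fm_1)^{O(1)}$. By Cramer's rule $\Gamma_0$ fixes a non-zero $w\in W$ of size at most $R$, if $C$ is large.

The whole group $\Gamma$ fixes $w$. Otherwise $\Gamma_0$ would lie in the intersection of $\Gamma$ with a hypersurface of bounded degree not containing it, in contradiction with (a) and \eqref{eq:rich}. Now \eqref{eq:stab} says that $y\in\cZ(\fm,R)$, and this contradicts (c). The proof of Proposition \ref{prop:beta} is complete.\qed

\section{Appendix: the local weights}\label{sec:app}
Fix $\fp\mid\fq$, a uniformizer $\varpi$ and an unramified additive character $\psi$ of $F_\fp$. Write $p=N(\fp)$ and $O=O_\fp$.

\begin{proposition}\label{prop:weights}
For $\sigma\in\cF(\fq)$ we have $w_\fp(\sigma)\geq1$, with equality if $\sigma_\fp$ has conductor $\fp^{n-1}$.
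\end{proposition}

\begin{proof}
In $\GL_m(F_\fp)$ let $N_m$ be the upper unipotent group, $K_m=\GL_m(O)$ and $J_m=(N_m\cap K_m)K_m(\fp)$. Let $\chi$ be the character $k\mapsto\psi(\varpi^{-1}\sum_ik_{i,i+1})$ of $J_m$. Put $a_m=\diag(\varpi^{1-m},\dots,\varpi^{-1},1)$, which we also view as an element of $\GL_{m-1}$. The groups $K_m$ and $N_m\cap K_m$ get volume $1$.

A $K_m(\fp)$-invariant Whittaker function $\mathsf W$ vanishes on $aK_m$, for diagonal $a$, unless all the ratios of consecutive entries of $a$ have absolute value at most $p$. Suppose that $\mathsf W(a)\neq0$ and that the $i$-th ratio has absolute value at most $1$. Put $z=\diag(\varpi1_i,1_{m-i})$. By the Iwahori factorization, the $K_m(\fp)$-average of $z\mathsf W$ is its average over the upper right block alone. So this average takes the value $\mathsf W(a)$ at $az^{-1}$. By iteration, a generic representation with a non-zero $K_m(\fp)$-fixed vector has one that does not vanish at $a_m$. Projecting, we get a $(J_m,\chi)$-equivariant $\mathsf W$ with $\mathsf W(a_m)=1$.

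On $\GL_{m-1}$, such a function is supported on $N_{m-1}a_mJ_{m-1}$. Indeed, if $\mathsf W(h)\neq0$, equivariance under the last column shows that the last row of $h$ is congruent to $(0,\dots,0,\varpi^{-1})$ modulo $O$. This makes $h$ block diagonal modulo $N_{m-1}$ and $K_{m-1}(\fp)$, and we repeat with the next column. In particular $\mathsf W$ is unique, since it is determined by its restriction to $\GL_{m-1}$. Its squared norm in $L^2(N_{m-1}\backslash\GL_{m-1})$ is
\[v_m=p^{-m(m-1)(m-2)/6}\,[K_{m-1}:J_{m-1}]^{-1}.\]

Realize $\pi_\fp$ and $\sigma_\fp$ in their Whittaker models for $\psi$ and $\bar\psi$, with these norms. For tempered representations one has \cite[Proposition 4.10]{Zha}
\[\int_{\GL_{n-1}}\langle h\mathsf W,\mathsf W\rangle\langle h\mathsf W',\mathsf W'\rangle\,\mathrm dh=c_\fp\,|Z(\tfrac12,\mathsf W,\mathsf W')|^2,\]
where $Z(s,\mathsf W,\mathsf W')=\int_{N_{n-1}\backslash\GL_{n-1}}\mathsf W\mathsf W'|\det|^{s-1/2}$ and $c_\fp$ depends only on the measures. The unramified case shows that $c_\fp=\prod_{i=1}^{n-2}(1-p^{-i})^{-1}$.

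Take for $\mathsf W$ and $\mathsf W'$ the equivariant vectors constructed above. Then $|Z(\frac12,\mathsf W,\mathsf W')|=v_n$, and $Z(\frac12,\mathsf W,\cdot)$ vanishes on the orthogonal complement of $\mathsf W'$. The translates of $\mathsf W$ by $K_{n-1}/J_{n-1}$ lie in $\mathcal V_\fp$ and have disjoint supports on $\GL_{n-1}$. Their contribution to $w_\fp(\sigma)$ is
\[[K_{n-1}:J_{n-1}]\,c_\fp\frac{v_n}{v_{n-1}}=c_\fp\,p^{-(n-1)(n-2)/2}\,[K_{n-2}:J_{n-2}]=1.\]
The other terms are non-negative, so $w_\fp(\sigma)\geq1$.

Suppose now that $\sigma_\fp$, which has depth zero, has conductor $\fp^{n-1}$. Then its $L$-factor is $1$, and $\gamma(s,\pi_\fp\times\sigma_\fp,\psi)$ is a constant times $p^{-n(n-1)s}$. On $\GL_{n-1}$, any $\mathsf W\in\mathcal V_\fp$ and its dual Whittaker function are supported where $|\det|\leq p^{n(n-1)/2}$, and equality holds only on $N_{n-1}a_nK_{n-1}$. Comparing powers of $p^s$ in the local functional equation \cite{JPSS}, we see that only this set contributes to $Z(s,\mathsf W,\cdot)$. A vector of $\mathcal V_\fp$ orthogonal to the translates above vanishes on it. So the other terms are zero.
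\end{proof}

\end{document}
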